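\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}

\title{On colour-avoiding monotone paths in complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $q$-colouring of the edges of the complete graph on $\{1,\ldots,N\}$ contains a monotone path on at least $N^{1-1/q}$ vertices which misses one of the colours. This is best possible whenever $N$ is a $q$-th power. The bound was known for Gallai colourings, but for arbitrary $3$-colourings the best estimate was $N^{1/2+\delta}$, with a tiny $\delta>0$ coming from the triangle removal lemma. The case $q=3$ answers a question of Loh and proves the conjecture of Gowers and Long that a $2$-increasing sequence in $[n]^3$ has length at most $n^{3/2}$. The proof is variational: we pass to sequences of boxes, and show that an extremal configuration with more than one box can be deformed in too many ways to be a local maximum.
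\end{abstract}

\maketitle

\section{Introduction}

An edge-colouring of a complete graph in which no triangle receives three different colours is known as a \emph{Gallai colouring}. By a theorem of Gallai~\cite{Gallai} (see also~\cite{GS}), every such colouring is built from $2$-coloured complete graphs by repeated substitution, and so extremal questions about them can often be settled by induction~\cite{FGP,Wagner}. Once rainbow triangles are permitted this decomposition is lost, and one may be left with the weak bounds given by the triangle removal lemma of Ruzsa and Szemer\'edi~\cite{RS}. Grebennikov, Mattos and Szab\'o~\cite{GMS} met this situation for colourings of $K_n$ whose rainbow triangles are edge-disjoint. The removal lemma shows that there are $o(n^2)$ such triangles, and they proved that the truth is polynomially smaller. Here we solve an older problem, due to Loh~\cite{Loh}, which also lies between Gallai colourings and the Ruzsa--Szemer\'edi problem.

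Let $K_N$ have vertex set $[N]=\{1,\ldots,N\}$. A path $v_1v_2\cdots v_\ell$ is \emph{monotone} if $v_1<\cdots<v_\ell$; equivalently, it is a directed path in the transitive tournament on $[N]$. For $1\le r<q$, let $f_{q,r}(N)$ be the largest $\ell$ such that every $q$-colouring of $E(K_N)$ has a monotone path on $\ell$ vertices which uses at most $r$ colours. A product colouring gives $f_{q,r}(N)\le\lceil N^{1/q}\rceil^r$. For $r=1$, the matching bound $f_{q,1}(N)\ge N^{1/q}$ is a form of the Erd\H{o}s--Szekeres theorem~\cite{ES}. Loh asked for the order of $f_{3,2}(N)$, for which these two facts only give
\[
N^{1/2}\le f_{3,2}(N)\le(1+o(1))N^{2/3}.
\]

Loh improved the lower bound by a factor of $e^{\Omega(\log^*N)}$ using the triangle removal lemma. Wagner~\cite{Wagner} proved that in a Gallai colouring one can always find a path on $N^{r/q}$ vertices with at most $r$ colours. Tidor, Wang and Yang~\cite{TWY} reduced Loh's problem to a class of highly structured colourings, but found that these need not have a Gallai decomposition. Gowers and Long~\cite{GL} obtained $f_{3,2}(N)\ge N^{1/2+\delta}$ for an extremely small $\delta>0$, and conjectured that $f_{3,2}(N)\ge N^{2/3}$. For more colours, Pohoata observed that a Fourier-analytic inequality of Sawin and Tao implies $f_{q,q-1}(N)\ge N^{1-2/q}$; see Fox, Sudakov and Wigderson~\cite[Section~1.2]{FSW}. To our knowledge, these were the best lower bounds on $f_{q,q-1}(N)$.

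Our main theorem gives the sharp bound for every number of colours.

\begin{theorem}\label{th:paths}
Let $q\ge2$ and let $c:E(K_N)\to[q]$ be any colouring. For $i\in[q]$, let $\ell_i$ be the maximum number of vertices in a monotone path with no edge of colour $i$. Then
\[
\ell_1\ell_2\cdots\ell_q\ge N^{q-1}.
\]
In particular, $f_{q,q-1}(N)\ge N^{1-1/q}$. Moreover, the last bound is an equality whenever $N$ is a $q$-th power.
\end{theorem}

The problem is better known in the following form. For $x,y\in\RR^q$, write $x<_sy$ if $x_i<y_i$ for at least $s$ indices $i$. A sequence $x^1,\ldots,x^N$ is \emph{$s$-increasing} if $x^a<_sx^b$ for all $a<b$. Gowers and Long showed that a $2$-increasing sequence in $[n]^3$ has length at most $n^{2-\eps}$ for some $\eps>0$, and they stated their conjecture as the bound $n^{3/2}$. This is the case $q=3$ of the next theorem.

\begin{theorem}\label{th:sequences}
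For $q\ge2$, every $(q-1)$-increasing sequence in $[n_1]\times\cdots\times[n_q]$ has length at most
\[
(n_1n_2\cdots n_q)^{1/(q-1)}.
\]
Moreover, the bound is attained in $[n]^q$ whenever $n$ is a $(q-1)$-th power.
\end{theorem}

We derive both theorems from an inequality for the continuous relaxation introduced by Gowers and Long~\cite{GL}. A \emph{box} is a product of $q$ closed intervals. We say that a sequence of boxes $B_p=\prod_{i=1}^q[a_i^p,b_i^p]$, $p\in[N]$, is \emph{$(q-1)$-increasing} if for all $p<p'$ we have $b_i^p\le a_i^{p'}$ for at least $q-1$ indices $i$.

\begin{theorem}\label{th:boxes}
Let $q\ge2$ and let $B_1,\ldots,B_N\subseteq[0,1]^q$ be a $(q-1)$-increasing sequence of boxes. Then
\[
\sum_{p=1}^N\vol(B_p)^{1/(q-1)}\le1.
\]
\end{theorem}

The proof uses neither the removal lemma nor a decomposition theorem. We fix $\theta>1/(q-1)$ and study a configuration which maximises $\sum_p\vol(B_p)^\theta$. The main point is that, if it has $M$ boxes, then it has at least $(q-1)(M-1)$ ``walls'' which can be moved independently of each other. For $q=2$, this is akin to the familiar fact that a generic partition of a rectangle into $M$ rectangles has $M-1$ maximal internal segments. A trace computation then produces a motion of the walls which increases the sum, unless $M\le1$.

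\begin{remark}
Wagner's theorem holds for Gallai colourings of arbitrary tournaments, but Theorem~\ref{th:paths} needs transitivity. For every $q\ge3$ there are arbitrarily large $q$-coloured tournaments on $N$ vertices in which every directed path missing a colour has at most $N^{1-1/(q-0.1)}$ vertices. For $q=3$ this is known~\cite{GL,FSW}, and the general case follows by a simple substitution. Theorem~\ref{th:paths} therefore shows that transitive tournaments are polynomially far from extremal for this problem. Fox, Sudakov and Wigderson~\cite{FSW} had expected them not to be extremal.
\end{remark}

We also give two applications. The first removes the Gallai assumption from Wagner's bound for monotone paths for many further pairs $(q,r)$, including all pairs with $r=2$. For the second, call a set $S\subseteq[n]^q$ \emph{$s$-comparable} if any two distinct $x,y\in S$ satisfy $x<_sy$ or $y<_sx$. Such sets encode the higher-dimensional versions of Stein's tripod packing problem; see~\cite{FSW}.

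\begin{theorem}\label{th:applications}
The following hold for fixed $q$ and $r$.
\begin{enumerate}
\item[$(i)$] If $q=ar+d$, where $a\ge1$ is an integer and $d$ is a positive divisor of $r$, then
\[
N^{r/q}\le f_{q,r}(N)\le(1+o(1))N^{r/q}.
\]
\item[$(ii)$] If $q\ge4$, then the largest $(q-1)$-comparable subset of $[n]^q$ has size $(1+o(1))n^{q/(q-1)}$.
\end{enumerate}
\end{theorem}

We do not know whether $f_{q,r}(N)\ge N^{r/q}$ for all $r<q$. The first case left open is $(q,r)=(5,3)$.

Section~\ref{sec:reduction} deduces the inequalities in Theorems~\ref{th:paths} and~\ref{th:sequences} from Theorem~\ref{th:boxes}, and Section~\ref{sec:constructions} contains the constructions. In Section~\ref{sec:upper} we prove Theorem~\ref{th:boxes} assuming three lemmas, whose proofs are given in Sections~\ref{sec:refine} and~\ref{sec:walls}. Theorem~\ref{th:applications} is proved in Section~\ref{sec:applications}.

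\section{Proof of Theorems~\ref{th:paths} and~\ref{th:sequences}}\label{sec:reduction}

Here we assume Theorem~\ref{th:boxes}. The statements about equality are verified in the next section.

Let $x^1,\ldots,x^N$ be a $(q-1)$-increasing sequence in $[n_1]\times\cdots\times[n_q]$, and put
\[
B_p=\prod_{i=1}^q\left[\frac{x_i^p-1}{n_i},\frac{x_i^p}{n_i}\right]\subseteq[0,1]^q.
\]
The entries are integers, so $x_i^p<x_i^{p'}$ implies $x_i^p\le x_i^{p'}-1$. Hence the boxes form a $(q-1)$-increasing sequence. Each has volume $(n_1\cdots n_q)^{-1}$, and Theorem~\ref{th:boxes} gives $N\le(n_1\cdots n_q)^{1/(q-1)}$. This is the bound in Theorem~\ref{th:sequences}.

For Theorem~\ref{th:paths} we use Seidenberg's labelling~\cite{Seidenberg}, as Loh~\cite{Loh} did. For $v\in[N]$ and $i\in[q]$, let $x_i^v\in[\ell_i]$ be the maximum number of vertices in a monotone path which ends at $v$ and has no edge of colour $i$. If $u<v$ and $i\ne c(uv)$, then any such path ending at $u$ can be extended to $v$, so $x_i^u<x_i^v$. Thus $x^1,\ldots,x^N$ is a $(q-1)$-increasing sequence in $[\ell_1]\times\cdots\times[\ell_q]$, and $N^{q-1}\le\ell_1\cdots\ell_q$.

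\section{Constructions}\label{sec:constructions}

We first recall the standard product colouring (see~\cite{Loh,GL}). Order $[m]^q$ lexicographically, and colour each pair by the first position in which its two elements differ. For $I\subseteq[q]$, let $v_I$ denote the restriction of $v\in[m]^q$ to the positions in $I$. If $u$ precedes $v$ and the colour of $uv$ lies in $I$, then $u_I$ strictly precedes $v_I$ in the lexicographic order. So a monotone path with all colours in $I$ has at most $m^{|I|}$ vertices. Taking $m=\lceil N^{1/q}\rceil$ and keeping any $N$ vertices, we get
\begin{equation}\label{eq:product}
f_{q,r}(N)\le\lceil N^{1/q}\rceil^r.
\end{equation}
Similarly, assign to $v\in[m]^q$ the vector whose $i$-th entry is the lexicographic rank of $v_{[q]\setminus\{i\}}$. These vectors form a $(q-1)$-increasing sequence of length $m^q$ in $[m^{q-1}]^q$. This proves the statements about equality in Theorems~\ref{th:paths} and~\ref{th:sequences}.

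\medskip

Next we construct the tournaments mentioned in the introduction; they are not used elsewhere. Gowers and Long~\cite{GL} proved that, for arbitrarily large $n$, there is a $2$-comparable subset of $[n]^3$ of size at least $n^{1.546}$. Let $m=\lfloor n^{0.54}\rfloor$ and keep $mn$ of its elements. Direct an edge from $x$ to $y$ when $x<_2y$, and give it a colour $i\in[3]$ such that both coordinates other than $i$ increase. The $j$-th coordinate strictly increases along any directed path missing the colour $j\in[3]$, so such a path has at most $n$ vertices.

Now take the product colouring of $[m]^{q-3}$ with the colours $4,\ldots,q$, direct its edges forwards, and replace each vertex by a copy of this tournament. The result has $N=m^{q-2}n$ vertices, and a directed path never returns to a copy that it has left. A path missing a colour $j\le3$ has at most $n$ vertices in each copy, and a path missing a colour $j\ge4$ meets at most $m^{q-4}$ copies. In both cases it has at most $m^{q-3}n=N/m$ vertices. For large $n$ we have $n\le m^{1.9}$, and so $m\ge N^{1/(q-0.1)}$, as required.

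\section{The upper bound}\label{sec:upper}

We now turn to Theorem~\ref{th:boxes}. Fix $q\ge2$. Instead of the boxes themselves, we shall work with a walk which traverses their diagonals.

A \emph{walk} is a sequence $X=(x^0,\ldots,x^T)$ of points of $[0,1]^q$ with $x^0=(0,\ldots,0)$ and $x^T=(1,\ldots,1)$. It is \emph{almost monotone} if for all $s<t$ there is at most one index $i$ with $x_i^s>x_i^t$. In other words,
\begin{equation}\label{eq:am}
s<t\ \text{ and }\ x_i^s>x_i^t\quad\Longrightarrow\quad x_j^s\le x_j^t\ \text{ for all }j\ne i.
\end{equation}
For $k\in[T]$, the $k$-th \emph{step} goes from $x^{k-1}$ to $x^k$ and has increment $\Delta^k=x^k-x^{k-1}$. We call it
\begin{itemize}
\item \emph{trivial} if $\Delta^k=0$;
\item an \emph{ascent} if $\Delta^k\ne0$ and $\Delta_i^k\ge0$ for all $i$;
\item an \emph{$i$-descent}, or just a \emph{descent}, if $\Delta_i^k<0$ and $\Delta_j^k=0$ for all $j\ne i$.
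\end{itemize}
An ascent is \emph{full} if $\Delta_i^k>0$ for all $i$. For $\theta>0$, define
\[
\Phi_\theta(X)=\sum_{k=1}^T\prod_{i=1}^q\max(\Delta_i^k,0)^\theta.
\]
Only the full ascents contribute to this sum.

A \emph{staircase} is an almost monotone walk in which every step is trivial, an ascent or a descent. Thus, whenever one coordinate of a staircase goes down, all the others stand still. Our first lemma says that it is enough to consider staircases. It is proved in Section~\ref{sec:refine}.

\begin{lemma}\label{lemma:refine}
Every almost monotone walk can be turned into a staircase by inserting finitely many points into those steps whose increment has a negative coordinate.
\end{lemma}

We next describe how a staircase $X$ can be deformed. Let $i\in[q]$ and $h\in[0,1]$. We say that step $k$ \emph{drops past $h$ in coordinate $i$} if
\[
x_i^{k-1}>h>x_i^k.
\]
These steps cut the set of times $\{t:x_i^t=h\}$ into consecutive groups, and we call the non-empty groups the \emph{$i$-walls at height $h$}. Explicitly, two times $s<t$ lie in the same $i$-wall if and only if $x_i^s=x_i^t$ and no step $k$ with $s<k\le t$ drops past this common value in coordinate $i$. For example, if the $i$-th coordinate reads $0,\frac12,0,\frac12,1$, then there is one $i$-wall at height $\frac12$. If it reads $0,\frac12,1,0,\frac12,1$, then there are two.

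No step drops past $0$ or $1$, so there is exactly one $i$-wall at each of these two heights. All the other $i$-walls are called \emph{inner}, and we denote their number by $w_i(X)$. A \emph{shift} of $X$ is a sequence $\eta=(\eta^0,\ldots,\eta^T)$ in $\RR^q$ such that, for every $i$, the function $t\mapsto\eta_i^t$ is constant on each $i$-wall and vanishes on the $i$-walls at heights $0$ and $1$. The shifts form a vector space $S_1\oplus\cdots\oplus S_q$, where $S_i$ consists of the shifts supported on coordinate $i$ and has dimension $w_i(X)$.

The second lemma shows that the inner walls can be moved independently and in both directions.

\begin{lemma}\label{lemma:slide}
Let $\eta$ be a shift of a staircase $X$. If $|\eps|$ is sufficiently small, then $X+\eps\eta$ is a staircase. Moreover, each coordinate of each of its increments has the same sign (positive, negative or zero) as in $X$.
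\end{lemma}

The third lemma shows that there are many inner walls. Call a staircase \emph{reduced} if it has no trivial step and no two consecutive descents.

\begin{lemma}\label{lemma:count}
If $X$ is a reduced staircase with $M$ full ascents, then
\[
w_1(X)+\cdots+w_q(X)\ge(q-1)(M-1).
\]
\end{lemma}

These two lemmas are proved in Section~\ref{sec:walls}.

\begin{proof}[\textbf{Proof of Theorem~\ref{th:boxes}, assuming Lemmas~\ref{lemma:refine}--\ref{lemma:count}}]
Fix $\theta>1/(q-1)$. We shall show that
\begin{equation}\label{eq:goal}
\Phi_\theta(X)\le1\qquad\text{for every staircase }X.
\end{equation}
This implies the theorem. Indeed, let $a^p$ and $b^p$ be the lower and upper corners of $B_p$. If $p<p'$, then $a_i^p\le b_i^p\le a_i^{p'}\le b_i^{p'}$ for at least $q-1$ indices $i$. Hence the walk
\[
(0,\ldots,0),\ a^1,\ b^1,\ a^2,\ b^2,\ \ldots,\ a^N,\ b^N,\ (1,\ldots,1)
\]
is almost monotone. By Lemma~\ref{lemma:refine}, it extends to a staircase which still contains the step from $a^p$ to $b^p$ for every $p$. Then \eqref{eq:goal} gives $\sum_p\vol(B_p)^\theta\le1$, and we let $\theta$ tend to $1/(q-1)$.

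\medskip
\textbf{An extremal staircase.}
Suppose that \eqref{eq:goal} fails for a staircase with $T_0$ steps. For each $T$, the staircases with $T$ steps form a compact set. Indeed, the definition only asks that certain differences $x^t-x^s$ lie in certain finite unions of closed cones. As $\Phi_\theta$ is continuous, we may choose a staircase $X=(x^0,\ldots,x^T)$ with $T\le T_0$ such that
\begin{enumerate}
\item[(a)] $\Phi_\theta(X)$ is as large as possible;
\item[(b)] subject to (a), $T$ is as small as possible;
\item[(c)] subject to (a) and (b), $Q(X):=\sum_{t,i}(x_i^t)^2$ is as large as possible.
\end{enumerate}

We claim that $X$ is reduced. If it had a trivial step, or two consecutive descents in the same coordinate, then we could delete one point and obtain a shorter staircase with the same value of $\Phi_\theta$, contrary to (b). Two consecutive descents in different coordinates are ruled out by \eqref{eq:am}.

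Let $K\subseteq[T]$ be the set of full ascents of $X$, and let $M=|K|$. For $k\in K$, put $\mu_k=\prod_i(\Delta_i^k)^\theta\in(0,1]$. Since $\sum_{k\in K}\mu_k=\Phi_\theta(X)>1$, we have $M\ge2$. We equip $\RR^K$ with the inner product
\[
\langle f,g\rangle=\sum_{k\in K}\mu_kf(k)g(k)
\]
and the corresponding norm. Let $\one\in\RR^K$ be the all-ones vector and let $H$ be its orthogonal complement, so that $\dim H=M-1\ge1$.

\medskip
\textbf{The first and second variations.}
Given a shift $\eta$ of $X$, define $u_1,\ldots,u_q\in\RR^K$ by
\[
u_i(k)=\frac{\eta_i^k-\eta_i^{k-1}}{\Delta_i^k}.
\]
By Lemma~\ref{lemma:slide}, for small $|\eps|$ the walk $X+\eps\eta$ is a staircase with $T$ steps whose set of full ascents is $K$. Therefore
\begin{align}
\Phi_\theta(X+\eps\eta)&=\sum_{k\in K}\mu_k\prod_{i=1}^q\big(1+\eps u_i(k)\big)^\theta\label{eq:exact}\\
&=\Phi_\theta(X)+\eps\theta\sum_{i=1}^q\langle\one,u_i\rangle+\frac{\eps^2\theta}{2}\bigg(\theta\Big\|\sum_{i=1}^qu_i\Big\|^2-\sum_{i=1}^q\|u_i\|^2\bigg)+O(|\eps|^3).\nonumber
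\end{align}
By (a), this function of $\eps$ has a local maximum at $0$. So every shift satisfies
\begin{equation}\label{eq:variation}
\sum_{i=1}^q\langle\one,u_i\rangle=0\qquad\text{and}\qquad\theta\Big\|\sum_{i=1}^qu_i\Big\|^2\le\sum_{i=1}^q\|u_i\|^2.
\end{equation}

The vector $u_i$ is a linear function of the component of $\eta$ in $S_i$. Let $U_i\subseteq\RR^K$ be the image of $S_i$ under this linear map. The components of $\eta$ can be chosen independently, so \eqref{eq:variation} holds for all $(u_1,\ldots,u_q)\in U_1\times\cdots\times U_q$. Taking all but one of these vectors to be zero, we see that $U_i\subseteq H$ for every $i$.

Furthermore, the map $S_i\to U_i$ is injective. Indeed, suppose that $\eta\ne0$ lies in its kernel. By \eqref{eq:exact}, for small $\eps>0$ both $X+\eps\eta$ and $X-\eps\eta$ satisfy (a) and (b). As $Q$ is strictly convex, one of them has a larger value of $Q$ than $X$, which contradicts (c). Hence $\dim U_i=w_i(X)$, and Lemma~\ref{lemma:count} gives
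\begin{equation}\label{eq:dimension}
\sum_{i=1}^q\dim U_i\ge(q-1)\dim H.
\end{equation}

\medskip
\textbf{An improving shift.}
Let $P_i:H\to H$ be the orthogonal projection onto $U_i$, and let $P=P_1+\cdots+P_q$. The operator $P$ is self-adjoint and its trace is $\sum_i\dim U_i$. By \eqref{eq:dimension}, it has an eigenvalue $\lambda\ge q-1$. Let $\varphi$ be a corresponding unit eigenvector, and take $u_i=P_i\varphi\in U_i$. Then
\[
\Big\|\sum_{i=1}^qu_i\Big\|^2=\|P\varphi\|^2=\lambda^2\qquad\text{and}\qquad\sum_{i=1}^q\|u_i\|^2=\sum_{i=1}^q\langle P_i\varphi,\varphi\rangle=\lambda.
\]
Now \eqref{eq:variation} gives $\theta\lambda^2\le\lambda$, and so $\theta\le1/\lambda\le1/(q-1)$. This contradicts the choice of $\theta$ and proves \eqref{eq:goal}.
\end{proof}

\section{Proof of Lemma~\ref{lemma:refine}}\label{sec:refine}

Let $X=(x^0,\ldots,x^T)$ be an almost monotone walk. Call a step \emph{bad} if it is not trivial, an ascent or a descent. The increment of a bad step has a negative coordinate. It is enough to subdivide one bad step into steps which are not bad while keeping the walk almost monotone, as we may then treat the bad steps one at a time.

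Suppose that step $k$ is bad. Write $u=x^{k-1}$ and $v=x^k$, and let $i$ be the index with $u_i>v_i$. List the values taken by the $i$-th coordinate of $X$ in the interval $[v_i,u_i]$ as
\[
u_i=h_0>h_1>\cdots>h_m=v_i.
\]
We shall go down through these heights one at a time, raising the other coordinates only as much as the earlier points require. For $a\in[m]$ and $j\ne i$, let
\begin{equation}\label{eq:z}
z_j^a=\max\{x_j^s:\ s\le k-1\text{ and }x_i^s>h_a\}.
\end{equation}
The set of times $s$ in \eqref{eq:z} contains $k-1$ and grows with $a$. Each such time satisfies $x_i^s>v_i$, and hence $x_j^s\le v_j$ by \eqref{eq:am}. Therefore
\begin{equation}\label{eq:sandwich}
u_j\le z_j^1\le\cdots\le z_j^m\le v_j\qquad\text{for all }j\ne i.
\end{equation}
Let $(h,z^a)$ denote the point whose $i$-th coordinate is $h$ and whose $j$-th coordinate is $z_j^a$ for $j\ne i$. Between $u$ and $v$ we insert the points
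\[
(h_0,z^1),\ (h_1,z^1),\ (h_1,z^2),\ (h_2,z^2),\ \ldots,\ (h_{m-1},z^m),\ (h_m,z^m).
\]
By \eqref{eq:sandwich}, they lie in $[0,1]^q$, and every new step is trivial, an ascent or an $i$-descent. Also, only the $i$-th coordinate can decrease between two new points. It remains to compare a new point $y=(h,z^a)$, where $h\in\{h_{a-1},h_a\}$, with the old points.

\medskip
\textbf{Case 1.} The old point is $x^s$ with $s\le k-1$.

If $x_i^s>h$, then $s$ is one of the times in \eqref{eq:z}, so $x_j^s\le y_j$ for all $j\ne i$. If $x_i^s\le h$, then any index $j$ with $x_j^s>y_j$ differs from $i$, and so satisfies $x_j^s>u_j$ by \eqref{eq:sandwich}. As $X$ is almost monotone, there is at most one such index.

\medskip
\textbf{Case 2.} The old point is $x^t$ with $t\ge k$.

Suppose first that $x_i^t<h$. The $i$-th coordinate of $X$ takes no value strictly between $h_a$ and $h_{a-1}$, so $x_i^t\le h_a$. Thus every time $s$ in \eqref{eq:z} satisfies $x_i^s>x_i^t$, and \eqref{eq:am} gives $x_j^s\le x_j^t$ for all $j\ne i$. Taking the maximum over $s$, we get $y_j\le x_j^t$ for all $j\ne i$. If instead $x_i^t\ge h$, then any index $j$ with $y_j>x_j^t$ differs from $i$, and so satisfies $v_j>x_j^t$ by \eqref{eq:sandwich}. Again there is at most one such index.

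\medskip
Hence the new walk is almost monotone, which proves the lemma.\qed

\section{Proof of Lemmas~\ref{lemma:slide} and~\ref{lemma:count}}\label{sec:walls}

A small shift preserves strict inequalities, so in Lemma~\ref{lemma:slide} we only have to worry about ties. A tie in one coordinate can be broken only if a descent drops past it, and we shall see that this descent keeps all the other coordinates in the right order.

\begin{proof}[\textbf{Proof of Lemma~\ref{lemma:slide}}]
Write $Y=X+\eps\eta=(y^0,\ldots,y^T)$, and let $|\eps|$ be so small that
\begin{equation}\label{eq:strict}
x_i^s<x_i^t\quad\Longrightarrow\quad y_i^s<y_i^t\qquad\text{for all }s,t\text{ and }i.
\end{equation}
The entries of $X$ which equal $0$ or $1$ do not move. By \eqref{eq:strict}, the other entries stay in $(0,1)$, so $Y$ is a walk. If $x_i^{k-1}=x_i^k$, then $k-1$ and $k$ lie in the same $i$-wall, and so $y_i^{k-1}=y_i^k$. Together with \eqref{eq:strict}, this shows that all coordinates of all increments keep their signs. In particular, every step of $Y$ is trivial, an ascent or a descent. It remains to prove that $Y$ is almost monotone.

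\begin{claim}\label{claim:strict}
If $s<t$ and $x_i^s>x_i^t$, then $y_j^s\le y_j^t$ for all $j\ne i$.
\end{claim}

\begin{proof}
Fix $j\ne i$. By \eqref{eq:am} we have $x_j^s\le x_j^t$. If this inequality is strict, then we are done by \eqref{eq:strict}. So assume that $x_j^s=x_j^t=h$. It suffices to show that $s$ and $t$ lie in the same $j$-wall, since then $y_j^s=y_j^t$.

If they do not, then there is a step $k$ with $s<k\le t$ and $x_j^{k-1}>h>x_j^k$. As $X$ is a staircase, this step is a $j$-descent, so $x_i^k=x_i^{k-1}$. We also have $x_j^s>x_j^k$ and $x_j^{k-1}>x_j^t$. Applying \eqref{eq:am} to the pairs $(s,k)$ and $(k-1,t)$, we obtain
\[
x_i^s\le x_i^k=x_i^{k-1}\le x_i^t,
\]
contrary to the hypothesis of the claim.
\end{proof}

Now let $s<t$ and suppose that $y_i^s>y_i^t$. We must show that $y_j^s\le y_j^t$ for all $j\ne i$. By \eqref{eq:strict} we have $x_i^s\ge x_i^t$, and if this inequality is strict, then Claim~\ref{claim:strict} applies. Otherwise $x_i^s=x_i^t$, and $s$ and $t$ lie in different $i$-walls because $y_i^s\ne y_i^t$. So there is an $i$-descent $k$ with $s<k\le t$ such that $x_i^s>x_i^k$ and $x_i^{k-1}>x_i^t$. Step $k$ is an $i$-descent of $Y$ as well. Applying Claim~\ref{claim:strict} to the pairs $(s,k)$ and $(k-1,t)$, we conclude that
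\[
y_j^s\le y_j^k=y_j^{k-1}\le y_j^t\qquad\text{for all }j\ne i.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lemma:count}}]
Let $X=(x^0,\ldots,x^T)$. For $i\in[q]$, let $A_i$ and $D_i$ be the numbers of steps $k$ with $\Delta_i^k>0$ and $\Delta_i^k<0$, respectively. We first count the walls in a single coordinate.

\begin{claim}\label{claim:one}
For every $i\in[q]$ we have $w_i(X)\ge A_i-D_i-1$.
\end{claim}

\begin{proof}
Call a pair of times $s<t$ a \emph{link} if $s$ and $t$ are consecutive elements of the same $i$-wall. The $i$-walls partition $\{0,\ldots,T\}$, so their number is $T+1$ minus the number of links. The links with $t=s+1$ correspond to the steps with $\Delta_i^k=0$, and there are $T-A_i-D_i$ of these.

Consider a link $(s,t)$ at height $h$ with $t\ge s+2$. The $i$-th coordinate does not equal $h$ at any time strictly between $s$ and $t$. If we had $x_i^{s+1}>h>x_i^{t-1}$, then some step between the times $s+1$ and $t-1$ would drop past $h$, which is impossible within a wall. Hence $x_i^{s+1}<h$ or $x_i^{t-1}>h$. That is, an $i$-descent starts at time $s$ or ends at time $t$. Each time is the first element of at most one link and the second element of at most one link. So there are at most $2D_i$ links with $t\ge s+2$.

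The number of $i$-walls is therefore at least
\[
(T+1)-(T-A_i-D_i)-2D_i=A_i-D_i+1,
\]
and all but two of them are inner.
\end{proof}

Let $L$ be the number of ascents of $X$ which are not full. A full ascent increases all $q$ coordinates and any other ascent increases at least one, so
\[
\sum_{i=1}^qA_i\ge qM+L.
\]
The walk stays in $[0,1]^q$, starts at $(0,\ldots,0)$ and ends at $(1,\ldots,1)$, so neither its first nor its last step is a descent. As $X$ is reduced, every descent is immediately preceded and followed by an ascent. Thus there are fewer descents than ascents, that is,
\[
\sum_{i=1}^qD_i\le M+L-1.
\]
Combining these two bounds with Claim~\ref{claim:one}, we get
\[
\sum_{i=1}^qw_i(X)\ge(qM+L)-(M+L-1)-q=(q-1)(M-1).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{th:applications}}\label{sec:applications}

The upper bound in part $(i)$ follows from \eqref{eq:product}. For the lower bound, consider a $q$-colouring of $E(K_N)$ in which every monotone path with at most $r$ colours has at most $n$ vertices. We show that $N\le n^{q/r}$ by induction on $a$.

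If $a=1$, then $q=r+d$ is divisible by $d$. Merge the colours into $q/d\ge2$ groups of size $d$. By Theorem~\ref{th:paths}, there is a monotone path on at least $N^{1-d/q}=N^{r/q}$ vertices which misses one of the groups. It uses at most $q-d=r$ of the original colours, so $n\ge N^{r/q}$.

If $a\ge2$, label each vertex $v$ by the maximum number of vertices in a monotone path which ends at $v$ and uses only the last $r$ colours. The labels lie in $[n]$, and the endpoints of any edge in one of these colours have different labels. So some set of at least $N/n$ vertices spans only the first $q-r=(a-1)r+d$ colours. The induction hypothesis gives $N/n\le n^{(q-r)/r}$, which proves $(i)$.

For part $(ii)$ we use the observation of Fox, Sudakov and Wigderson~\cite[Section~1.2]{FSW} that, when $q\ge4$, every $(q-1)$-comparable set $S$ can be ordered into a $(q-1)$-increasing sequence. Indeed, the relation $<_{q-1}$ defines a tournament on $S$. Along each of its edges at most one coordinate fails to increase. In a cyclic triangle some coordinate would therefore increase along all three edges, which is impossible. So the tournament is transitive, and Theorem~\ref{th:sequences} gives $|S|\le n^{q/(q-1)}$. On the other hand, the sequence constructed in Section~\ref{sec:constructions} with $m=\lfloor n^{1/(q-1)}\rfloor$ is a $(q-1)$-comparable subset of $[n]^q$ of size $m^q=(1-o(1))n^{q/(q-1)}$.\qed

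\begin{thebibliography}{99}

\bibitem{ES} P.~Erd\H{o}s and G.~Szekeres, \emph{A combinatorial problem in geometry}, Compositio Math. \textbf{2} (1935), 463--470.

\bibitem{FGP} J.~Fox, A.~Grinshpun and J.~Pach, \emph{The Erd\H{o}s--Hajnal conjecture for rainbow triangles}, J. Combin. Theory Ser. B \textbf{111} (2015), 75--125.

\bibitem{FSW} J.~Fox, B.~Sudakov and Y.~Wigderson, \emph{Color-avoiding directed paths in tournaments}, arXiv:2512.10438.

\bibitem{Gallai} T.~Gallai, \emph{Transitiv orientierbare Graphen}, Acta Math. Acad. Sci. Hungar. \textbf{18} (1967), 25--66.

\bibitem{GL} W.~T.~Gowers and J.~Long, \emph{The length of an $s$-increasing sequence of $r$-tuples}, Combin. Probab. Comput. \textbf{30} (2021), 686--721; arXiv:1609.08688.

\bibitem{GMS} A.~Grebennikov, L.~Mattos and T.~Szab\'o, \emph{On almost Gallai colourings in complete graphs}, arXiv:2503.17334.

\bibitem{GS} A.~Gy\'arf\'as and G.~Simonyi, \emph{Edge colorings of complete graphs without tricolored triangles}, J. Graph Theory \textbf{46} (2004), 211--216.

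\bibitem{Loh} P.-S.~Loh, \emph{Directed paths: from Ramsey to Ruzsa and Szemer\'edi}, arXiv:1505.07312.

\bibitem{RS} I.~Z.~Ruzsa and E.~Szemer\'edi, \emph{Triple systems with no six points carrying three triangles}, Combinatorics (Keszthely, 1976), Colloq. Math. Soc. J\'anos Bolyai \textbf{18} (1978), 939--945.

\bibitem{Seidenberg} A.~Seidenberg, \emph{A simple proof of a theorem of Erd\H{o}s and Szekeres}, J. London Math. Soc. \textbf{34} (1959), 352.

\bibitem{TWY} J.~Tidor, V.~Y.~Wang and B.~Yang, \emph{1-color-avoiding paths, special tournaments, and incidence geometry}, arXiv:1608.04153.

\bibitem{Wagner} A.~Z.~Wagner, \emph{Large subgraphs in rainbow-triangle free colorings}, J. Graph Theory \textbf{86} (2017), 141--148; arXiv:1612.00471.

\end{thebibliography}

\end{document}
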